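\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Regularization of fluid equations by additive noise]
{$C^\infty$-regularization of the Euler and Navier--Stokes equations by additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

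\begin{abstract}
We construct a stationary Gaussian noise, smooth in space, whose addition makes the incompressible Euler and Navier--Stokes equations on the torus globally well posed. Almost surely, for all smooth initial conditions and forces, all starting times, all viscosities $\nu\ge0$ and all non-zero noise intensities, the solutions driven by the time-mollified noise converge on every bounded interval, without renormalization. The limit does not depend on the mollifier and defines a $C^\infty$ flow, which for the Euler equations consists of diffeomorphisms. The noise is a lacunary series of travelling shear waves. On average these waves act as a dispersion which leaves large scales unchanged and stops the transfer of energy to small scales.
\end{abstract}

\maketitle

\section{Introduction and main results}

An ill-posed differential equation can become well posed when an irregular path is added to it. For Brownian paths this goes back to Zvonkin and Veretennikov \cite{Zv,Ve}, and a path-wise theory was developed by Davie \cite{Da} and by Catellier and Gubinelli \cite{CG}. The strongest form of the phenomenon was found by Harang and Perkowski \cite{HP}. They exhibit Gaussian processes $w$ such that, outside of a single null set, the ODE $y_t=x+\int_0^tb(y_\tau)d\tau+w_t$ has a local $C^\infty$ flow for every tempered distribution $b$.

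Much of the motivation for this theory comes from fluid dynamics, see \cite{Fl}. Let $d\ge2$, let $\TT^d=(\RR/2\pi\ZZ)^d$, and let $V$ be the Fr\'echet space of smooth, divergence free vector fields on $\TT^d$ with mean zero. With the Leray projection $P$ and $B(u,z)=P(u\cdot\nabla z)$, consider
\begin{equation}\label{eq:main}
u_t=u_0+\int_s^t\big(\nu\Delta u_\tau-B(u_\tau,u_\tau)+f_\tau\big)d\tau+\sigma w_t .
\end{equation}
These are the Navier--Stokes equations ($\nu>0$) or the Euler equations ($\nu=0$), started at time $s$, with a smooth force $f$ and an additive noise of intensity $\sigma$. For $\sigma=0$ and $d=3$, recent preprints construct finite time singularities from smooth data, for the Euler equations \cite{ABC} and for the Navier--Stokes equations with a smooth force \cite{LR}; see the references there for the first constructions. We do not use these results, but they sharpen an old question: is there a noise $w$ for which \eqref{eq:main} is globally well posed?

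Several noises which depend on the solution are known to prevent blow-up. Linear and superlinear multiplicative noise is treated in \cite{GV,BMX}. Flandoli and Luo \cite{FL} showed that a transport noise in the vorticity equation controls the Navier--Stokes equations with high probability, provided it is tuned to a bound on the initial condition. This was turned into a deterministic transport term in \cite{FHLN}, and developed further in \cite{Ag,ABL,JR}. Less is known about additive noise. For a force that is white in time one has Markov selections of weak solutions \cite{DD,FR}. Chen \cite{Ch} obtains global solutions of the Navier--Stokes equations with high probability from a noise of additive type combined with a small multiplicative one. In control theory \cite{AS,Sh,Ne} an additive force steers the solution, but the force is chosen after the initial condition.

In this article we answer the question affirmatively, in a form parallel to \cite{HP}. One fixed Gaussian noise works almost surely, with a null set that is independent of $u_0$, $s$, $f$, $\nu$ and $\sigma$, and the resulting flow is smooth. The noise is the time derivative of a $\frac12$-H\"older path, so we first say what we mean by a solution. As is customary for singular stochastic PDEs, we mollify. A \emph{mollifier} is a real Schwartz function $\rho$ on $\RR$ with integral one, and $w^\delta$ denotes the convolution in time of $w$ with $\delta^{-1}\rho(\cdot/\delta)$. A compact interval $I\ni s$ is called \emph{admissible} if $s=\min I$ or $\nu=0$.

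\begin{defn}\label{def:solution}
Let $Y:\RR\to V$ be continuous and bounded, let $w=\partial_tY$, and let $I$ be admissible. For $v\in C(I,V)$ we call $u=v+\sigma w$ the \emph{solution} to \eqref{eq:main} on $I$ if the following holds for every mollifier. For all small $\delta>0$ the equation with $w^\delta$ in place of $w$ has a classical solution $u^\delta$ on $I$, and $u^\delta-\sigma w^\delta\to v$ in $C(I,V)$ as $\delta\to0$.
\end{defn}

There is at most one solution, it satisfies $v_s=u_0$, and for smooth $w$ it is the classical one. We call a map $V\to V$ \emph{smooth} if it sends smooth curves to smooth curves. On a Fr\'echet space this is equivalent to the existence and continuity of all iterated directional derivatives, see \cite{KM}. Let $(g_j)_{j\ge1}$ be independent complex Gaussian variables with rotation invariant law and $\mathbb E|g_j|^2=1$.

\begin{thm}\label{thm:main}
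Let $d\ge2$. There are deterministic $k_j\in\ZZ^d\setminus\{0\}$, unit vectors $a_j\perp k_j$, numbers $c_j>0$ and frequencies $\omega_j\in\RR$ with $|\omega_{j+1}|\ge2|\omega_j|\ge2$, such that the centered Gaussian field
\begin{equation}\label{eq:noise}
w_t(x)=\sum_{j\ge1}c_j|\omega_j|^{1/2}\big(g_je^{i(k_j\cdot x-\omega_jt)}+\bar g_je^{-i(k_j\cdot x-\omega_jt)}\big)a_j
\end{equation}
has the following properties outside of a single null set.
\begin{enumerate}[label=\rm(\roman*),leftmargin=1cm]
\item $w=\partial_tY$, where $Y:\RR\to V$ is bounded and $\frac12$-H\"older continuous in every Sobolev norm.
\item For all $\sigma\neq0$, $\nu\ge0$, $f\in C^\infty(\RR,V)$, $s\in\RR$ and $u_0\in V$, equation \eqref{eq:main} has a solution $u=v+\sigma w$ on every admissible interval.
\item For fixed $\sigma,\nu,f$, the map $\Phi_{s,t}(u_0):=v_t$ is continuous in $(s,t,u_0)$ and smooth in $u_0$. It satisfies $\Phi_{\tau,t}\circ\Phi_{s,\tau}=\Phi_{s,t}$ for $s\le\tau\le t$. If $\nu=0$, this holds for all $s,\tau,t$, and every $\Phi_{s,t}$ is a diffeomorphism of $V$.
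\end{enumerate}
\end{thm}

The law of $w$ is invariant under translations of time and space, because these only rotate the $g_j$. The next result shows that the limit contains no hidden correction term, and that a weak noise does not disturb the classical dynamics before a singularity forms.

\begin{prop}\label{prop:consistency}
Outside of the null set of Theorem~\ref{thm:main} the following also holds.
\begin{enumerate}[label=\rm(\roman*),leftmargin=1cm]
\item There are deterministic $n_m\uparrow\infty$ such that, if $W^m$ is $\sigma$ times the sum of the first $n_m$ terms of \eqref{eq:noise}, then every solution satisfies, in $V$,
\[
v_t=u_0+\lim_{m\to\infty}\int_s^t\big(\nu\Delta(v+W^m)-B(v+W^m,v+W^m)+f\big)_\tau\,d\tau .
\]
\item If \eqref{eq:main} with $\sigma=0$ has a smooth solution $\bar u$ on $I$, then $v\to\bar u$ in $C(I,V)$ as $\sigma\to0$.
\end{enumerate}
\end{prop}

\begin{rem}
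The noise is designed for the purpose. Its parameters are chosen inductively and are not explicit, and its spectrum is discrete. The path $w$ is about as rough in time as white noise, so the force $\sigma\partial_tw$ is one derivative rougher, and only $u-\sigma w$ has values at fixed times. We make no claim about forces that are white in time, about weak solutions other than those of Definition~\ref{def:solution}, or about the equation with $\sigma=0$.
\end{rem}

The mechanism differs from that of \cite{HP}, since local times are not available in infinite dimensions. Each term of \eqref{eq:noise} is a fast travelling shear wave. On average it acts on the rest of the fluid as a Fourier multiplier. Summed over the polarizations $a\perp k$, this multiplier is
\begin{equation}\label{eq:Sk}
S_k(\xi)=i\big(|\xi|^2-|k|^2\big)\Big(\frac1{|\xi+k|^2}-\frac1{|\xi-k|^2}\Big)P_\xi k\otimes P_\xi k ,
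\end{equation}
where $P_\xi$ is the orthogonal projection onto $\xi^\perp$, and $S_k(\pm k)=0$. Two facts drive the proof: $S_k$ is skew-adjoint, and linear combinations of the $S_k$ can produce any dispersion relation on any finite set of modes. We group the waves into blocks. The $m$-th block produces a dispersion which vanishes on the low modes and makes the interactions with a long range of higher modes non-resonant. It therefore prevents blow-up for data of size $m$, while it hardly changes the solutions that earlier blocks already control.

Several ingredients have well known ancestors. Fast oscillations generate Lie brackets \cite{KJ}, and the resulting effect on a fluid is related to the anisotropic kinetic alpha effect \cite{FSS}. In two dimensions, commutators of linearized Euler operators at opposite wave vectors were used in \cite{BP}. Averaging out non-resonant interactions is the method of \cite{Sc,BMN}, and regularization through dispersion is the theme of \cite{ChG}. Our corrected energy is in the spirit of the estimates for rough transport terms in \cite{HLN}. Series of increasingly rough noises appear in \cite{ABP,HP}.

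The remaining sections are arranged as follows:
\begin{itemize}[leftmargin=1cm]
\item Section~\ref{sec:essentials} fixes the notation and collects the classical energy estimates.
\item Section~\ref{sec:waves} computes the multiplier generated by one wave and justifies the averaging.
\item Section~\ref{sec:dispersion} constructs a dispersion that prevents blow-up.
\item Section~\ref{sec:noise} builds the noise, one block at a time.
\item Section~\ref{sec:flow} proves Theorem~\ref{thm:main} and Proposition~\ref{prop:consistency}.
\end{itemize}

\section{Essentials of multipliers and energy estimates}\label{sec:essentials}

\subsection{Function spaces}
To obtain the smoothness of the flow together with its existence, we let all fields depend on a parameter $\lambda\in\TT$. Let $\cV$ be the space of smooth $u:\TT^d\times\TT\to\RR^d$ with $u(\cdot,\lambda)\in V$ for all $\lambda$. We regard $V$ as a subspace of $\cV$. The operators $\nabla,\Delta,P,B$ act only on $x\in\TT^d$, whereas the norms
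\[
\|u\|_r^2=\sum_{|\alpha|\le r}\|\partial^\alpha u\|^2_{L^2(\TT^{d+1})}
\]
involve all $d+1$ variables. The scalar product is $\langle\cdot,\cdot\rangle_r$, and $\|u\|_{I,r}=\sup_{t\in I}\|u_t\|_r$ for paths. We fix an integer $p>\frac{d+3}2$, so that $\|\cdot\|_p$ controls the Lipschitz norm. In all estimates $r\ge p$ is an integer.

A \emph{multiplier} is an operator $A$ which acts on the coefficient of $e^{i\xi\cdot x}$, $\xi\in\ZZ^d\setminus\{0\}$, by a linear map $A(\xi)$ of $\xi^\perp\subset\CC^d$, such that $A(-\xi)=\overline{A(\xi)}$ and $\|A\|:=\sup_\xi|A(\xi)|<\infty$. Then $\|Au\|_r\le\|A\|\|u\|_r$. We call $A$ \emph{skew} if all $A(\xi)$ are anti-Hermitian, in which case $\langle Au,u\rangle_r=0$. The projection $\Pi_N$ onto $|\xi|\le N$ satisfies $\|u-\Pi_Nu\|_r\le C_rN^{-1}\|u\|_{r+1}$.

For $u,z\in\cV$ and $|\beta|\le r$ we have
\begin{align}
\|B(u,z)\|_r&\le C_r\|u\|_r\|z\|_{r+1},\label{eq:product}\\
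\|\partial^\beta B(u,z)-u\cdot\nabla\partial^\beta z\|_{L^2}&\le C_r\big(\|u\|_p\|z\|_r+\|u\|_r\|z\|_p\big).\label{eq:commutator}
\end{align}
The first bound is the algebra property of Sobolev spaces. For the second, write the difference as $P[\partial^\beta,u\cdot\nabla]z-(1-P)(u\cdot\nabla\partial^\beta z)$. The first term is covered by the usual commutator estimate \cite[Chapter~3]{MB}. The second equals $-(1-P)(\partial^\beta z\cdot\nabla u)$, because $u\cdot\nabla y$ and $y\cdot\nabla u$ have the same divergence for $u,y\in\cV$. Since $u\cdot\nabla$ is skew in $L^2$, it follows that
\begin{equation}\label{eq:energy}
|\langle B(u,z),z\rangle_r|\le C_r\big(\|u\|_p\|z\|_r+\|u\|_r\|z\|_p\big)\|z\|_r .
\end{equation}

\subsection{Fluid equations with a multiplier}
Let $I\ni s$ be admissible, let $F\in C(I,\cV)$, and consider
\begin{equation}\label{eq:A}
\partial_tu+B(u,u)=(\nu\Delta+A)u+F,\qquad u_s\in\cV .
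\end{equation}
By the energy method \cite[Chapter~3]{MB}, which only uses \eqref{eq:product} and \eqref{eq:energy}, there is a unique maximal solution with values in $\cV$. It can be continued as long as $\|u_t\|_p$ stays bounded. We write all proofs for $t\ge s$. If $\nu=0$, they apply in the same way to $t\le s$.

In the next two lemmas $A=S+E$, where $S$ is skew, $\|E\|\le M$ and $|I|\le M$. It is essential that the constants depend only on $d$, $r$ and $M$, and not on $S$.

\begin{lem}\label{lem:persistence}
If $u$ solves \eqref{eq:A} on $I$ and $\|u\|_{I,p},\|u_s\|_r,\|F\|_{I,r}\le M$, then $\|u\|_{I,r}\le C$.
\end{lem}

\begin{proof}
By \eqref{eq:energy}, $\frac d{dt}\|u\|_r^2\le C(1+\|u\|_r^2)$. Apply Gronwall's lemma.
\end{proof}

\begin{lem}\label{lem:stability}
Let $y$ solve \eqref{eq:A} on $I$ with $F+R$ in place of $F$, and let $\|y\|_{I,r+1}\le M$. There are $\eta_0,C>0$ such that if $\|R\|_{I,r}+\|u_s-y_s\|_r\le\eta\le\eta_0$, then the solution $u$ to \eqref{eq:A} exists on $I$ and $\|u-y\|_{I,r}\le C\eta$.
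\end{lem}

\begin{proof}
The difference $z=u-y$ solves $\partial_tz+B(u,z)+B(z,y)=(\nu\Delta+A)z-R$. As long as $\|z\|_r\le1$, the bounds \eqref{eq:product} and \eqref{eq:energy} give $\frac d{dt}\|z\|_r^2\le C(\|z\|_r^2+\eta^2)$. Hence $\|z\|_r\le C\eta$, which is less than $1$ for small $\eta_0$.
\end{proof}

We collect the \emph{data} in $\theta=(\nu,s,I,u_0,f)$, where $u_0\in\cV$ and $f\in C(I,V)$, and we set
\[
\Theta_m^r=\big\{\theta:\ \nu,\ |I|,\ \|u_0\|_{r+4},\ \|f\|_{I,r+4}\le m\big\}\subset\Theta_m^p .
\]
For a smooth path $W:\RR\to V$, let $u$ solve \eqref{eq:A} with $F=f+\partial_tW$ and $u_s=u_0+W_s$, and put
\[
v[A,W]:=u-W .
\]
Thus $v[0,\sigma w^\delta]$ is the function $u^\delta-\sigma w^\delta$ of Definition~\ref{def:solution}. Any bound on $\|v[A,W]\|_{I,r}$, or on a difference of such functions, includes the statement that they exist on all of $I$. A set $\cW$ of smooth paths is \emph{bounded} if $\sup_{W\in\cW}(\|W\|_{\RR,r}+\|\partial_tW\|_{\RR,r})<\infty$ for every $r$.

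\section{Averaging operators associated to travelling waves}\label{sec:waves}

Let $k\in\ZZ^d\setminus\{0\}$ and let $a\perp k$ be a real unit vector. The \emph{wave} with frequency $\omega\in\RR\setminus\{0\}$ and amplitude $\gamma\in\CC$, and its primitive, are
\begin{equation}\label{eq:wave}
w_t(x)=2|\omega|^{1/2}\operatorname{Re}\big(\gamma e^{i(k\cdot x-\omega t)}\big)a,\qquad
Y_t(x)=2|\omega|^{1/2}\operatorname{Re}\Big(\frac{\gamma}{-i\omega}e^{i(k\cdot x-\omega t)}\Big)a .
\end{equation}
In this section $w$ and $Y$ always have this meaning. We write
\[
L_\psi z=B(\psi,z)+B(z,\psi)
\]
for the linearization of the nonlinearity at $\psi$. Divergence free fields with Fourier support in $\{\pm k\}$ are orthogonal to $k$ and depend only on $k\cdot x$. Therefore
\begin{equation}\label{eq:parallel}
B(\psi,\psi')=0\qquad\text{if $\psi,\psi'\in V$ have Fourier support in }\{\pm k\}.
\end{equation}

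\subsection{The effective multiplier}
After complexification we have $L_{ae^{\pm ik\cdot x}}=iJ_\pm$, where
\[
J_\pm\big(be^{i\xi\cdot x}\big)=P_{\xi\pm k}\big[(a\cdot\xi)b\pm(b\cdot k)a\big]e^{i(\xi\pm k)\cdot x},\qquad b\in\xi^\perp .
\]
(The bracket vanishes if $\xi\pm k=0$.) Hence
\[
L_w=i|\omega|^{1/2}\big(\gamma e^{-i\omega t}J_++\bar\gamma e^{i\omega t}J_-\big),\qquad
L_Y=\frac{|\omega|^{1/2}}{\omega}\big(-\gamma e^{-i\omega t}J_++\bar\gamma e^{i\omega t}J_-\big),
\]
and the commutator of these operators does not depend on time:
\begin{equation}\label{eq:G}
G:=\tfrac12[L_w,L_Y]=\sgn(\omega)|\gamma|^2G_{k,a},\qquad\text{where } G_{k,a}:=i[J_+,J_-].
\end{equation}

\begin{lem}\label{lem:symbol}
$G_{k,a}$ is a multiplier. Its sum over an orthonormal basis of vectors $a\in k^\perp$ is the skew multiplier $S_k$ in \eqref{eq:Sk}.
\end{lem}

\begin{proof}
The operator $D=[J_+,J_-]$ preserves wave vectors, and $iD$ preserves real fields by \eqref{eq:G}. If $\xi$ is parallel to $k$, then $a\cdot\xi=b\cdot k=0$, so $D(\xi)=0$, in agreement with \eqref{eq:Sk}.

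Otherwise let $K=\{\xi,k\}^\perp$, which does not change when $\xi$ is shifted by a multiple of $k$. A vector $b\in\xi^\perp$ is determined by $b\cdot k$ and by its component $b_K$ in $K$. Let $b^\pm$ be the coefficient of $J_\pm(be^{i\xi\cdot x})$. Since $[(a\cdot\xi)b\pm(b\cdot k)a]\cdot(\xi\pm k)=\pm2(a\cdot\xi)(b\cdot k)$, we find
\[
b^\pm\cdot k=(a\cdot\xi)\,q_\pm(\xi)\,(b\cdot k),\qquad b^\pm_K=(a\cdot\xi)b_K\pm(b\cdot k)a_K,\qquad q_\pm(\xi):=\frac{|\xi|^2-|k|^2}{|\xi\pm k|^2}.
\]
Applying these formulas twice gives
\begin{align}
(D(\xi)b)\cdot k&=(a\cdot\xi)^2\big(q_+(\xi-k)q_-(\xi)-q_-(\xi+k)q_+(\xi)\big)(b\cdot k)\notag\\
&=(a\cdot\xi)^2\frac{|k|^2}{|\xi|^2}\big(|\xi|^2-|k|^2\big)\Big(\frac1{|\xi+k|^2}-\frac1{|\xi-k|^2}\Big)(b\cdot k),\label{eq:Dk}\\
(D(\xi)b)_K&=(a\cdot\xi)\big(q_+(\xi)+q_-(\xi)-2\big)(b\cdot k)\,a_K .\label{eq:DK}
\end{align}
By \eqref{eq:Dk}, the component of $D(\xi)b$ along $P_\xi k$ is that of $b$ times a factor $O(|\xi|^{-1})$. Moreover $q_++q_--2=O(|\xi|^{-2})$. Thus $|D(\xi)|=O(|\xi|^{-1})$, and $G_{k,a}$ is a multiplier.

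Now sum over $a$. The vector $\sum_a(a\cdot\xi)a=P_k\xi$ is orthogonal to $K$, so the terms \eqref{eq:DK} add up to zero. In \eqref{eq:Dk} we use $|k|^2\sum_a(a\cdot\xi)^2=|k|^2|P_k\xi|^2=|\xi|^2|P_\xi k|^2$. This yields \eqref{eq:Sk}, which is $i$ times a real symmetric matrix.
\end{proof}

Let $\cS$ be the real linear span of the $S_k$, $k\in\ZZ^d\setminus\{0\}$. All its elements are skew.

\begin{lem}\label{lem:interpolation}
For every $N'\ge1$ and every odd real function $\phi$ on $\{\xi\in\ZZ^d:0<|\xi|\le N'\}$ there is $S\in\cS$ with $S(\xi)=i\phi(\xi)\,\mathrm{Id}$ for $0<|\xi|\le N'$.
\end{lem}

\begin{proof}
Let $\Xi$ contain one point of each pair $\pm\xi$ with $0<|\xi|\le N'$. Since $S_k(\xi)$ is odd in $\xi$, it suffices to show that the families $(-iS_k(\xi))_{\xi\in\Xi}$ span the space of all families of real symmetric maps of $\xi^\perp$. Suppose that $(T_\xi)_{\xi\in\Xi}$ is orthogonal to all of them, where $T_\xi$ is a real symmetric matrix with $T_\xi\xi=0$. Then
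\[
\sum_{\xi\in\Xi}\big(|\xi|^2-|k|^2\big)\Big(\frac1{|\xi+k|^2}-\frac1{|\xi-k|^2}\Big)\,k\cdot T_\xi k=0
\]
for all but finitely many $k\in\ZZ^d$. After clearing denominators this is an identity in $\RR[k_1,\dots,k_d]$. The polynomials $|k\pm\xi|^2$ are pairwise non-proportional. They are irreducible, because $d\ge2$ and each has a single real zero. Hence $|k-\xi|^2$ divides $|\xi|^2-|k|^2$ or $k\cdot T_\xi k$. Neither of these quadratic polynomials has a linear term, while $|k-\xi|^2$ has one. The only possibility is $T_\xi=0$.
\end{proof}

\subsection{Averaging of a single wave}

\begin{prop}\label{prop:wave}
Fix $k$, $a$, $m\in\mathbb N$, a bounded set $\cW$, and $M,\eps>0$. There is $\omega_0$ with the following property. Let $w$ be a wave with $|\omega|\ge\omega_0$ and $|\gamma|\le M$, and let $G$ be given by \eqref{eq:G}. Let $\|A\|\le M$, $W\in\cW$, $p\le r\le p+m$ and $\theta\in\Theta_m^r$. Then
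\[
\|v[A+G,W]\|_{I,p}\le M\quad\Longrightarrow\quad\big\|v[A,W+w]-v[A+G,W]\big\|_{I,r}\le\eps .
\]
\end{prop}

\begin{proof}
Constants may depend on $k,a,m,\cW,M$, but not on $\omega$. We write $\epsilon=|\omega|^{-1/2}\le1$, so that $Y=O(\epsilon)$ and $w=O(\epsilon^{-1})$ in every spatial norm. Let $F=f+\partial_tW$ and $\bar y=v[A+G,W]+W$. By Lemma~\ref{lem:persistence} and the equation,
\[
\|\bar y\|_{I,r+4}+\|\partial_t\bar y\|_{I,r+2}\le C .
\]
By \eqref{eq:parallel} we have $B(w,w)=0$, so $y=v[A,W+w]+W$ solves
\begin{equation}\label{eq:y}
\partial_ty+B(y,y)+L_wy=(\nu\Delta+A)y+F+(\nu\Delta+A)w,\qquad y_s=\bar y_s .
\end{equation}
We show that $\|y-\bar y\|_{I,r}\le C\epsilon$ for small $\epsilon$.

\emph{Step 1: An approximate solution.} Put
\[
\tilde y=\bar y-L_Y\bar y+\tfrac12L_Y^2\bar y+(\nu\Delta+A)Y,\qquad\text{so that}\quad\|\tilde y-\bar y\|_{I,r+2}\le C\epsilon .
\]
We have $L_w(\nu\Delta+A)Y=0$ by \eqref{eq:parallel}, and $\partial_t(\frac12L_Y^2)=L_wL_Y-G$ by \eqref{eq:G}. Therefore
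\[
\partial_t\tilde y+L_w\tilde y=\partial_t\bar y-G\bar y+(\nu\Delta+A)w+\big(-L_Y+\tfrac12L_Y^2\big)\partial_t\bar y+\tfrac12L_wL_Y^2\bar y .
\]
The last two terms are $O(\epsilon)$ in $\|\cdot\|_r$. Moreover, $\partial_t\bar y-G\bar y=(\nu\Delta+A)\bar y-B(\bar y,\bar y)+F$, and replacing $\bar y$ by $\tilde y$ on the right hand side costs $O(\epsilon)$. So $\tilde y$ satisfies the differential equation in \eqref{eq:y} up to an error $O(\epsilon)$. The difference $z=y-\tilde y$ then has $\|z_s\|_r\le C\epsilon$ and solves
\begin{equation}\label{eq:z}
\partial_tz+L_wz+B(y,z)=\nu\Delta z+h,\qquad\|h\|_r\le C(\|z\|_r+\epsilon),
\end{equation}
where $h$ collects $Az$, $-B(z,\tilde y)$ and the error.

\emph{Step 2: A corrected energy.} For $\psi\in V$ we expand $2\langle L_\psi z,z\rangle_r$ by the Leibniz rule. The Leray projection can be dropped, and the terms $\int(\psi\cdot\nabla\partial^\alpha z)\cdot\partial^\alpha z$ vanish. Hence $2\langle L_\psi z,z\rangle_r=Q_\psi(z,z)$ for a symmetric form
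\[
Q_\psi(z,z')=\sum_{|\alpha|,|\beta|\le r}\int_{\TT^{d+1}}\partial^\alpha z\cdot c_{\alpha\beta}\,\partial^\beta z',\qquad c_{\alpha\beta}=c_{\beta\alpha}^{T},
\]
whose matrix coefficients depend linearly on the derivatives of $\psi$ up to order $r+1$. With $[\psi]=\|\psi\|_{C^{r+2}}$ we have, for $u,z,z'\in\cV$,
\begin{align*}
|Q_\psi(z,z')|&\le C[\psi]\,\|z\|_r\|z'\|_r,\\
|Q_\psi(z,B(u,z))|&\le C[\psi]\,\|u\|_r\|z\|_r^2,\\
|Q_\psi(z,\Delta z)|&\le C[\psi]\,\|\nabla z\|_r^2 .
\end{align*}
For the second bound, replace $\partial^\beta B(u,z)$ by $u\cdot\nabla\partial^\beta z$ using \eqref{eq:commutator}. By symmetry, an integration by parts then moves $u\cdot\nabla$ onto $c_{\alpha\beta}$. The third bound follows from an integration by parts and the Poincar\'e inequality in $x$.

For small $\epsilon$, the quantity $\cE=\|z\|_r^2+Q_Y(z,z)$ lies between $\frac12\|z\|_r^2$ and $2\|z\|_r^2$. When we differentiate it, the large term $-2\langle L_wz,z\rangle_r$ cancels against $Q_{\partial_tY}(z,z)=Q_w(z,z)$. What remains is
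\[
\frac{d\cE}{dt}=-2\nu\|\nabla z\|_r^2+2\langle z,h-B(y,z)\rangle_r+2Q_Y\big(z,\nu\Delta z+h-B(y,z)-L_wz\big).
\]
For small $\epsilon$, the term $2\nu Q_Y(z,\Delta z)$ is absorbed by the first one. Furthermore,
\[
|Q_Y(z,L_wz)|\le C[Y]\,\|w\|_{r+1}\|z\|_r^2\le C\|z\|_r^2 .
\]
As long as $\|z\|_r\le1$ we have $\|y\|_r\le C$, and so $\frac d{dt}\cE\le C(\cE+\epsilon^2)$ by \eqref{eq:energy} and \eqref{eq:z}. Gronwall's lemma gives $\|z\|_r\le C\epsilon$. For small $\epsilon$ this is less than $1$, so the solution and the bound extend to all of $I$.
\end{proof}

\section{Regularizing dispersions}\label{sec:dispersion}

We first show that a skew multiplier which vanishes on sufficiently many low modes does not disturb a smooth solution, however large it is on the other modes.

\begin{prop}\label{prop:transparent}
Fix $m\in\mathbb N$, a bounded set $\cW$, and $M,\eps>0$. There are $N\in\mathbb N$ and $\eta\in(0,1]$ with the following property. Let $S$ be skew with $S\Pi_N=0$, and let $\|E\|\le\eta$, $W\in\cW$, $p\le r\le p+m$ and $\theta\in\Theta_m^r$. Then
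\[
\|v[0,W]\|_{I,p}\le M\quad\Longrightarrow\quad\big\|v[S+E,W]-v[0,W]\big\|_{I,r}\le\eps .
\]
\end{prop}

\begin{proof}
Let $F=f+\partial_tW$ and $u=v[0,W]+W$. By Lemma~\ref{lem:persistence}, $\|u\|_{I,r+4}\le C$. Since $S\Pi_N=0$, the function $y=\Pi_Nu$ solves \eqref{eq:A} with $A=S+E$ and force $F+R$, where
\[
R=B(y,y)-\Pi_NB(u,u)-Ey-(1-\Pi_N)F .
\]
By \eqref{eq:product}, $\|R\|_{I,r}+\|u-y\|_{I,r}\le C(N^{-1}+\eta)$. The claim follows from Lemma~\ref{lem:stability}, whose constants do not depend on $S$.
\end{proof}

Among these harmless multipliers there are some which prevent blow-up.

\begin{prop}\label{prop:global}
Fix $m,N\in\mathbb N$ and a bounded set $\cW$. There are $M'>0$ and a non-zero $S\in\cS$ with $S\Pi_N=0$ such that
\[
\|v[\kappa S+E,W]\|_{I,p}\le M'\qquad\text{for all }\kappa\ge m^{-2},\ \|E\|\le1,\ W\in\cW,\ \theta\in\Theta_m^p .
\]
\end{prop}

\begin{proof}
Let $u$ solve \eqref{eq:A} with $F=f+\partial_tW$, $u_s=u_0+W_s$ and $A=\tilde S+E$, where $\tilde S$ is skew and will be chosen below. Let $K$ bound $\|u_s\|_{p+2}$ and $\|F\|_{I,p+2}$ for all $W\in\cW$ and $\theta\in\Theta_m^p$. Put $h=(1-\Pi_N)u$.

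\emph{Step 1: A conditional bound.} Suppose that $u$ exists on $J=[s,t_1]\subset I$ and that
\begin{equation}\label{eq:flux}
\Big|\int_s^t\langle B(u,u),h\rangle_p\,d\tau\Big|\le1,\qquad t\in J .
\end{equation}
We claim that $\|u\|_{J,p}\le M_0-1$ for a constant $M_0>K+1$ which depends only on $K,m,N$.

Multipliers commute with $\Pi_N$. So the energy identity for $h$, together with \eqref{eq:flux} and Gronwall's lemma, gives $\|h\|_{J,p}\le C(K,m)$. The $L^2(\TT^d)$ energy identity for fixed $\lambda$, to which neither $B$ nor $\tilde S$ contributes, gives $\sup_\lambda\|u_t(\cdot,\lambda)\|_{L^2(\TT^d)}\le C(K,m)$. The bilinear map $\Pi_NB(u,z)=\Pi_NP\operatorname{div}(u\otimes z)$ is bounded from $L^2(\TT^d)\times L^2(\TT^d)$ into a finite-dimensional space. By the Leibniz rule and the Gagliardo--Nirenberg inequality in $\lambda$, applied to $L^2(\TT^d)$-valued functions,
\[
\|\Pi_NB(u,u)\|_p\le C_N\sup_\lambda\|u(\cdot,\lambda)\|_{L^2(\TT^d)}\,\|u\|_p\le C\big(1+\|\Pi_Nu\|_p\big).
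\]
Thus $\frac d{dt}\|\Pi_Nu\|_p^2\le C(1+\|\Pi_Nu\|_p^2)$, and the claim follows.

\emph{Step 2: Choice of the dispersion.} Suppose now that $\|u\|_{J,p}\le M_0$. By Lemma~\ref{lem:persistence}, $\|u\|_{J,p+2}\le M_1$ with $M_1$ independent of $\tilde S$. If we replace $u$ by $u'=\Pi_{N'}u$ and $h$ by $h'=(1-\Pi_N)u'$, then by \eqref{eq:product} the integral in \eqref{eq:flux} changes by at most $CmM_1^3/N'$. We fix an integer $N'>N$ for which this is at most $\frac12$.

Let $\phi$ be an odd function on $\{0<|\xi|\le N'\}$ which vanishes for $|\xi|\le N$ and takes pairwise distinct odd integer values for $|\xi|>N$. If $\xi_1+\xi_2+\xi_3=0$ with $0<|\xi_l|\le N'$, and if at least one $|\xi_l|$ exceeds $N$, then
\begin{equation}\label{eq:nonresonant}
|\phi(\xi_1)+\phi(\xi_2)+\phi(\xi_3)|\ge1 .
\end{equation}
Indeed, if one or three of the terms are non-zero, the sum is odd. If exactly two are non-zero and they cancel, then the two wave vectors are opposite and the third is $0$, which is excluded. Let $S_0\in\cS$ be given by Lemma~\ref{lem:interpolation} for this $\phi$, and take $\tilde S=\Lambda S_0$ with $\Lambda>0$.

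\emph{Step 3: Averaging.} Still assuming $\|u\|_{J,p}\le M_0$, write
\[
u'_t(x,\lambda)=\sum_{0<|\xi|\le N'}e^{i\Lambda\phi(\xi)t}\,b_\xi(t,\lambda)\,e^{i\xi\cdot x}.
\]
Up to a unimodular factor, $\partial_tb_\xi$ is a Fourier coefficient of $\nu\Delta u-B(u,u)+Eu+F$. So $b_\xi$ and $\partial_tb_\xi$ are bounded in $H^p(\TT)$, uniformly in $\Lambda$. The function $\langle B(u',u'),h'\rangle_p$ is a finite sum, over triples as in \eqref{eq:nonresonant}, of terms
\[
e^{i\Lambda(\phi(\xi_1)+\phi(\xi_2)+\phi(\xi_3))t}\;T_{\xi_1,\xi_2,\xi_3}(b_{\xi_1},b_{\xi_2},b_{\xi_3}),
\]
with bounded trilinear forms $T_{\xi_1,\xi_2,\xi_3}$ on $H^p(\TT)$. An integration by parts in time shows that its integral over $[s,t]$ is at most $C/\Lambda$ in absolute value, where $C$ depends only on $K,m,M_1,N'$. Hence \eqref{eq:flux} holds whenever $\Lambda\ge\Lambda_0:=2C$.

For such $\Lambda$, Step 1 improves the bound $\|u\|_{J,p}\le M_0$ to $\|u\|_{J,p}\le M_0-1$. By continuity, $u$ exists on all of $I$ and $\|u\|_{I,p}\le M_0$. It remains to set $S=m^2\Lambda_0S_0$ and $M'=M_0+\sup_{W\in\cW}\|W\|_{\RR,p}$.
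\end{proof}

\section{Construction of the Gaussian noise}\label{sec:noise}

Given parameters $(k_j,a_j,c_j,\omega_j)$ and a weight $\mu_j\in\CC$, let $w_j(\mu_j)$ be the wave \eqref{eq:wave} with $(k,a,\omega)=(k_j,a_j,\omega_j)$ and amplitude $\gamma=\mu_jc_jg_j$. The weights will account for the noise intensity and for the mollification. For a finite or infinite sequence of weights we put
\[
[\mu]=\max\Big\{\sup_j|\mu_j|,\ \sum_j\big||\mu_{j+1}|^2-|\mu_j|^2\big|\Big\}.
\]

\subsection{One block of waves}
The multiplier of Proposition~\ref{prop:global} relies on exact cancellations, which random amplitudes and mollification could destroy. We protect them by splitting the multiplier into many small pieces, arranged cyclically.

\begin{prop}\label{prop:block}
Fix $m\in\mathbb N$, a bounded set $\cW$, $M\ge1$, $\eps\in(0,1)$ and $\bar\omega\ge1$. There are a constant $M''$, deterministic parameters $(k_j,a_j,c_j,\omega_j)_{j\le n}$ with $|\omega_1|\ge2\bar\omega$ and $|\omega_{j+1}|\ge2|\omega_j|$, and an event $\cG$ of probability at least $1-2^{-m}$ on which the following holds for all $W\in\cW$.
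\begin{enumerate}[label=\rm(\alph*),leftmargin=1cm]
\item $c_j|g_j||k_j|^m\le1$ for all $j\le n$.
\item If $[\mu]\le m$, $p\le r\le p+m$, $\theta\in\Theta_m^r$ and $\|v[0,W]\|_{I,p}\le M$, then
\[
\Big\|v\Big[0,W+\sum_{j\le n}w_j(\mu_j)\Big]-v[0,W]\Big\|_{I,r}\le\eps .
\]
\item If $m^{-1}\le|\sigma|\le m$ and $\theta\in\Theta_m^p$, then $\|v[0,W+\sum_{j\le n}w_j(\sigma)]\|_{I,p}\le M''$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N,\eta$ be given by Proposition~\ref{prop:transparent} with $\eps/2$ in place of $\eps$. Then let $S,M'$ be given by Proposition~\ref{prop:global}. By Lemma~\ref{lem:symbol},
\[
S=\sum_{j=1}^q\beta_jG_{k_j,a_j}\qquad\text{with }\beta_j\in\RR\setminus\{0\}.
\]

\emph{Step 1: The amplitudes.} For a large integer $\ell$ we put $n=\ell q$ and extend $(\beta_j,k_j,a_j)$ periodically to $j\le n$. We set $c_j=(|\beta_j|/\ell)^{1/2}$ and prescribe $\sgn\omega_j=\sgn\beta_j$. By \eqref{eq:G}, the wave $w_j(\mu_j)$ generates the multiplier $|\mu_j|^2G_j$, where $G_j=\ell^{-1}|g_j|^2\beta_jG_{k_j,a_j}$. Define $E_j$ by
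\[
G_1+\dots+G_j=\frac jn\,S+E_j,\qquad0\le j\le n .
\]
If all $|g_j|^2$ were equal to their mean $1$, we would have $\max_j\|E_j\|=O(\ell^{-1})$. Kolmogorov's maximal inequality, applied in each residue class modulo $q$, therefore shows that $\max_j\|E_j\|\to0$ in probability as $\ell\to\infty$. The probability that (a) fails is at most $\ell qe^{-c\ell}$ for some $c>0$. So we can fix $\ell$ such that the event
\[
\cG=\Big\{\text{(a) holds and }\max_j\|E_j\|\le\frac{\eta}{m^2+m}\Big\}
\]
has probability at least $1-2^{-m}$. From now on we work on $\cG$ and assume $[\mu]\le m$. Summation by parts gives
\begin{equation}\label{eq:abel}
\sum_{j\le n}|\mu_j|^2G_j=\kappa S+E,\qquad\kappa=\frac1n\sum_{j\le n}|\mu_j|^2,\qquad\|E\|\le\eta .
\end{equation}

\emph{Step 2: The frequencies.} For $0\le j\le n$ let
\[
A_j=\sum_{l>j}|\mu_l|^2G_l,\qquad W_j=W+\sum_{l\le j}w_l(\mu_l),\qquad v_j=v[A_j,W_j].
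\]
Thus $v_0=v[\kappa S+E,W]$, and $v_n$ is the solution in (b). By (a), all amplitudes are at most $m$ in absolute value, and $\|A_j\|$ has a deterministic bound. Put $M''=\max\{M+1,M'\}+1$.

We choose $|\omega_1|,\dots,|\omega_n|$ one after the other. Once the first $j-1$ of them are fixed, $W_{j-1}$ ranges over a deterministic bounded set. Since $A_{j-1}=A_j+|\mu_j|^2G_j$, Proposition~\ref{prop:wave} provides a deterministic $|\omega_j|$, as large as we like, such that for $p\le r\le p+m$ and $\theta\in\Theta_m^r$,
\[
\|v_{j-1}\|_{I,p}\le M''\quad\Longrightarrow\quad\|v_j-v_{j-1}\|_{I,r}\le\frac{\eps}{2n}.
\]
By induction on $j$ we conclude that
\begin{equation}\label{eq:chain}
\|v_0\|_{I,p}\le M''-1\quad\Longrightarrow\quad\|v_n-v_0\|_{I,r}\le\frac\eps2 .
\end{equation}

In case (b), Proposition~\ref{prop:transparent} and \eqref{eq:abel} give $\|v_0-v[0,W]\|_{I,r}\le\eps/2$. In particular $\|v_0\|_{I,p}\le M+1$, and (b) follows from \eqref{eq:chain}. In case (c) we have $\kappa=\sigma^2\ge m^{-2}$. Proposition~\ref{prop:global} gives $\|v_0\|_{I,p}\le M'$, and (c) follows from \eqref{eq:chain} with $r=p$.
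\end{proof}

\subsection{The infinite series of blocks}\label{sec:series}
We start with $n_0=0$ and $M_1=1$. Suppose that $M_m$ and the parameters with $j\le n_{m-1}$ have been chosen. Let $\cW_m$ be the set of all sums over $j\le n_{m-1}$ of waves with parameters $(k_j,a_j,\omega_j)$ and amplitudes $|\gamma_j|\le m^2$. This set is bounded and deterministic. Put
\begin{equation}\label{eq:epsm}
\eps_m=2^{-m}\Big(1+\sup_{W\in\cW_m}\|W\|_{\RR,m}\Big)^{-1}.
\end{equation}
We apply Proposition~\ref{prop:block} to $m$, $\cW_m$, $M_m$, $\eps_m$ and $\bar\omega=|\omega_{n_{m-1}}|$ (with $\bar\omega=1$ for $m=1$), using the next unused variables $g_j$. This defines the parameters for $n_{m-1}<j\le n_m$, an event $\cG_m$ and a constant $M_m''$. We then set
\[
M_{m+1}=\max\{M_m,M_m''\}+2 .
\]
This completes the definition of \eqref{eq:noise}.

By the Borel--Cantelli lemma, almost surely there is $m_*$ such that $\cG_m$ occurs for all $m\ge m_*$. This is the only null set that we discard, and from now on the realization is fixed. By Proposition~\ref{prop:block}(a),
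\begin{equation}\label{eq:br}
b_r:=\sup_jc_j|g_j||k_j|^r<\infty\qquad\text{for every }r\ge0 .
\end{equation}

\section{Global existence and flow differentiability}\label{sec:flow}

For an infinite sequence of weights $\mu$ we write
\[
W^m(\mu)=\sum_{j\le n_m}w_j(\mu_j),\qquad v^m(\mu)=v[0,W^m(\mu)],
\]
and we identify a number $\sigma$ with the constant sequence. Once a truncation of the noise controls the solution, all later blocks are small perturbations, uniformly in the weights.

\begin{lem}\label{lem:cauchy}
Let $m_0\ge\max\{m_*,b_0\}$, $\theta\in\Theta^p_{m_0}$ and $[\mu]\le m_0$. Assume that
\begin{equation}\label{eq:start}
\|v^{m_0}(\mu)\|_{I,p}\le M_{m_0+1}-1 .
\end{equation}
Then $v^m(\mu)$ exists on $I$ for all $m\ge m_0$, and
\[
\|v^m(\mu)-v^{m-1}(\mu)\|_{I,r}\le\eps_m\qquad\text{whenever }m>m_0,\ p\le r\le p+m,\ \theta\in\Theta_m^r .
\]
In particular $v^m(\mu)$ converges in $C(I,\cV)$ to a limit $v(\mu)$, uniformly over all $\mu$ as above.
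\end{lem}

\begin{proof}
All amplitudes are at most $m_0b_0\le m_0^2$, so $W^{m-1}(\mu)\in\cW_m$ for $m\ge m_0$. We argue by induction on $m>m_0$. The bounds for $r=p$ at the earlier steps give
\[
\|v^{m-1}(\mu)\|_{I,p}\le M_{m_0+1}-1+\sum_{l\ge1}\eps_l\le M_m .
\]
Hence Proposition~\ref{prop:block}(b) applies to the $m$-th block. For the last statement, note that for fixed $r$ we have $\theta\in\Theta_m^r$ for all large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $Y^j$ be the primitive \eqref{eq:wave} of $w_j(1)$. By \eqref{eq:br},
\[
\|Y^j\|_{\RR,r}\le Cb_r|\omega_j|^{-1/2},\qquad\|Y^j_t-Y^j_{t'}\|_r\le Cb_r|\omega_j|^{-1/2}\min\{1,|\omega_j||t-t'|\}.
\]
Since $|\omega_{j+1}|\ge2|\omega_j|$, the series $Y=\sum_jY^j$ converges uniformly, and $\|Y_t-Y_{t'}\|_r\le Cb_r|t-t'|^{1/2}$.

(ii) Fix $\sigma\ne0$ and data $\theta$, where we allow $u_0\in\cV$. Let $\rho$ be a mollifier, and put
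\[
\chi(y)=\int_\RR\rho(\tau)e^{iy\tau}d\tau,\qquad\mu_j^\delta=\sigma\chi(\delta\omega_j).
\]
Then $\sigma w^\delta=\sum_jw_j(\mu_j^\delta)$. The function $|\chi|^2$ is an even Schwartz function and $|\omega_j|$ is increasing, so $\sup_{\delta\ge0}[\mu^\delta]<\infty$. Choose $m_0\ge\max\{m_*,b_0,|\sigma|^{-1},\sup_\delta[\mu^\delta]\}$ with $\theta\in\Theta^p_{m_0}$. Proposition~\ref{prop:block}(c), applied to the block $m_0$ and to $W=W^{m_0-1}(\sigma)\in\cW_{m_0}$, gives
\begin{equation}\label{eq:base}
\|v^{m_0}(\sigma)\|_{I,p}\le M_{m_0}''\le M_{m_0+1}-2 .
\end{equation}
By Lemma~\ref{lem:cauchy}, $v:=v(\sigma)=\lim_mv^m(\sigma)$ exists in $C(I,\cV)$. It does not depend on $\rho$.

For fixed $m$, the finite sum $W^m(\mu^\delta)$ and its time derivative converge to those of $W^m(\sigma)$ as $\delta\to0$, uniformly in time and in every spatial norm. By Lemma~\ref{lem:stability}, $v^m(\mu^\delta)\to v^m(\sigma)$ in $C(I,\cV)$ for every fixed $m\ge m_0$. In view of \eqref{eq:base}, the weights $\mu^\delta$ thus satisfy \eqref{eq:start} for all small $\delta$. The convergence in Lemma~\ref{lem:cauchy} is uniform over these weights, so we may exchange the limits:
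\[
v(\mu^\delta)\to v\quad\text{in }C(I,\cV)\text{ as }\delta\to0 .
\]
Finally, fix a small $\delta>0$. Since $\chi$ decays rapidly, \eqref{eq:br} shows that $W^m(\mu^\delta)\to\sigma w^\delta$ as $m\to\infty$, together with the time derivative and in every spatial norm. Passing to the limit in the equation for $v^m(\mu^\delta)$, we see that $v(\mu^\delta)+\sigma w^\delta$ is the classical solution $u^\delta$ on $I$. So $v+\sigma w$ is the solution in the sense of Definition~\ref{def:solution}.

(iii) Let $\Phi^m_{s,t}(u_0)=v^m_t(\sigma)$, and fix $r$ and $R$. The number $m_0$ in \eqref{eq:base} can be chosen uniformly for $|s|,|t|\le R$ and $\|u_0\|_{r+4}\le R$. On this set $\Phi^m$ is defined for large $m$ and is continuous by Lemmas~\ref{lem:persistence} and~\ref{lem:stability}. By Lemma~\ref{lem:cauchy} it converges to $\Phi$ uniformly in $\|\cdot\|_r$. Hence $\Phi$ is continuous.

The points $\Phi^m_{s,\tau}(u_0)$ converge in $V$, so they stay in such a set for every $r$. The identity $\Phi^m_{\tau,t}\circ\Phi^m_{s,\tau}=\Phi^m_{s,t}$ therefore passes to the limit. For $\nu=0$ it holds for all $s,\tau,t$, and then $\Phi_{t,s}$ is the inverse of $\Phi_{s,t}$.

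To prove smoothness, consider a smooth curve in $V$. Near any given parameter value it agrees with a periodic one, that is, with some $u_0\in\cV$. The classical equation holds for each $\lambda$ separately, so the limit $v$ constructed in (ii) satisfies $v_t(\cdot,\lambda)=\Phi_{s,t}(u_0(\cdot,\lambda))$. Since $v_t\in\cV$, this is a smooth curve in $V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:consistency}]
(i) Write $v^m=v^m(\sigma)$ and $W^m=W^m(\sigma)$. We have
\[
v^m_t=u_0+\int_s^t\big(\nu\Delta(v^m+W^m)-B(v^m+W^m,v^m+W^m)+f\big)_\tau\,d\tau .
\]
By \eqref{eq:product} and Lemma~\ref{lem:cauchy}, for large $m$, replacing $v^m$ by $v$ changes the integrand in $\|\cdot\|_r$ by at most
\[
C\big(1+\|W^m\|_{\RR,r+1}\big)\|v-v^m\|_{I,r+2}\le C\big(1+\|W^m\|_{\RR,r+1}\big)\sum_{l>m}\eps_l .
\]
For large $m$ we have $W^m\in\cW_l$ for all $l>m$. By \eqref{eq:epsm}, the right hand side is then at most $C2^{-m}$, and (i) follows.

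(ii) Since $M_m\to\infty$, we can choose $m_0\ge\max\{m_*,b_0\}$ with $\theta\in\Theta^p_{m_0}$ and $\|\bar u\|_{I,p}\le M_{m_0+1}-2$. By Lemma~\ref{lem:stability}, $v^m(\sigma)\to\bar u$ in $C(I,V)$ as $\sigma\to0$, for every fixed $m$. In particular \eqref{eq:start} holds for all small $\sigma$. The uniform convergence in Lemma~\ref{lem:cauchy} again allows us to exchange the limits, and we obtain $v(\sigma)\to\bar u$.
\end{proof}

\end{document}
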